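\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Rm}{\operatorname{Rm}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title[Gibbs measures as Bowen-Margulis measures]{Gibbs measures as Bowen-Margulis measures: prescribing the length spectrum in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

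\begin{document}

\begin{abstract}
Let $M$ be a manifold with pinched negative curvature and bounded geometry, compact or not. We realize every reversible H\"older time change of its geodesic flow inside the geodesic flow of a complete $C^k$ metric with pinched negative curvature on $M\times\R^d$, in a way that accounts for the whole nonwandering set. This turns reversible Gibbs measures into Bowen-Margulis measures. When $M$ is closed, it determines the marked length spectra of all convex cocompact manifolds with the same fundamental group. They include the length spectra of Green metrics and of Anosov representations. For a generic time change, $d$ has to grow with $k$.
\end{abstract}

\maketitle

\section*{Introduction}

The geodesic flow of a negatively curved manifold has an invariant measure determined by the metric alone, the \emph{Bowen-Margulis measure}, and a large family of \emph{Gibbs measures}, indexed by H\"older potentials. On noncompact manifolds, the theory was first developed for the former (see \cite{OP}, \cite{Ro}), and then extended to the latter by Paulin-Pollicott-Schapira \cite{PPS}. The study of finiteness followed the same path. The criterion of Dal'bo-Otal-Peign\'e \cite{DOP} was extended to potentials by Coud\`ene \cite{Cou} and to all manifolds by Pit-Schapira \cite{PS}, which led to the notion of strong positive recurrence \cite{ST}, \cite{GST}. Examples are much easier to produce with potentials than with metrics, for which one relies on special constructions such as that of Peign\'e \cite{Pe}.

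One may therefore ask how much more general Gibbs measures really are. On a closed manifold $M$, Ledrappier \cite{Le} and Hamenst\"adt \cite{Ha} showed that Gibbs measures, H\"older cocycles on the boundary and their periods are equivalent data. A negatively curved metric on $M$ gives such data, its periods being its marked length spectrum, and on surfaces they determine the metric \cite{Ot}, \cite{Cr}. The inverse problem is to decide which periods are the lengths of the closed geodesics of some negatively curved manifold, of any dimension.

The closest results that we know of are of two kinds. In the coarse setting, Cantrell, Mart\'inez-Granado and Reyes \cite{CMR} relate time changes to invariant hyperbolic metrics on the group, and Buyalo \cite{Bu} fills certain M\"obius structures on the circle by Gromov hyperbolic spaces. In infinite dimension, Burger-Iozzi-Monod \cite{BIM} and Monod-Py \cite{MP} realize rescalings of the length spectra of trees and of real hyperbolic spaces. None of these gives a finite-dimensional Riemannian manifold.

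Our purpose is to solve the Riemannian problem. We show that reversibility and positivity are the only constraints, and that compactness is not needed.

We first fix some terminology. A complete manifold has \emph{bounded geometry} if its injectivity radius is bounded below and each covariant derivative of its curvature is bounded. This covers closed manifolds, all their Riemannian covers, and convex cocompact hyperbolic manifolds. H\"older functions are bounded and uniformly H\"older. We write $(g^t)$ for the geodesic flow of $M$, and $\int_x^y f$ for the integral of $f$ along a geodesic segment of the universal cover.

\begin{defi}[Speed functions]
A function $f$ on $T^1M$ is \emph{reversible} if $f(-v)=f(v)$. A \emph{speed function} is a reversible H\"older function with $\inf f>0$.
\end{defi}

\begin{theo}[Realization of time changes]\label{thm:main}
Let $M$ be a complete manifold with pinched negative curvature and bounded geometry, $f$ a speed function and $k\ge2$ an integer. There exist $d\ge1$, a complete $C^k$ metric with pinched negative curvature on $N=M\times\R^d$, with geodesic flow $(g_N^s)$, and a proper, uniformly continuous injection $h:T^1M\to T^1N$ such that the following holds.
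\begin{enumerate}
\item[$(i)$] We have $h(-v)=-h(v)$ and $h(g^tv)=g_N^s h(v)$, where $s=\int_0^tf(g^rv)\,dr$.
\item[$(ii)$] The image of $h$ contains the nonwandering set of $(g^s_N)$.
\item[$(iii)$] In the universal cover of $N$, the distance from $(x,0)$ to $(y,0)$ is $\int_x^yf+O(1)$.
\end{enumerate}
In particular, the closed geodesic of $N$ homotopic to a closed geodesic $p$ of $M$ has length $\int_pf$.
\end{theo}

No smallness assumption is made on the oscillation of $f$ or on its H\"older norm. Given a potential $F$, denote by $P(F)$ its pressure and by $m_F$ a Gibbs measure, as in \cite{PPS}.

\begin{theo}[Gibbs measures are Bowen-Margulis measures]\label{thm:gibbs}
Let $M$ be as above and nonelementary, and let $F$ be a reversible H\"older potential with $\sup F<P(F)$. Apply Theorem \ref{thm:main} to $f=P(F)-F$. Then $N$ has critical exponent $1$, and $h_*(f\,m_F)$ is a Bowen-Margulis measure of $N$. It is finite (respectively conservative, ergodic) if and only if $m_F$ is.
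\end{theo}

For these potentials, the finiteness problem of \cite{PS} is thus an instance of the same problem for $F=0$, and each finite Gibbs measure yields a manifold with finite Bowen-Margulis measure. When $M$ is closed, every reversible H\"older potential is cohomologous to one with $\sup F<P(F)$.

Now let $M=\Gamma\backslash X$ be closed, with marked length spectrum $\ell_M$. The \emph{periods} of a H\"older cocycle $\sigma:\Gamma\times\partial_\infty X\to\R$ are the numbers $\sigma(\gamma,\gamma^+)$, where $\gamma^+$ is the attracting fixed point of $\gamma$.

\begin{theo}[Characterization of length spectra]\label{thm:mls}
Let $M=\Gamma\backslash X$ be a closed negatively curved manifold and $k\ge2$. For a function $\ell$ on the nontrivial conjugacy classes of $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[$(i)$] $\ell$ is the marked length spectrum of a convex cocompact $C^k$ Riemannian manifold with pinched negative curvature and fundamental group $\Gamma$.
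\item[$(ii)$] $\ell$ gives the periods of a H\"older cocycle, $\ell(\gamma^{-1})=\ell(\gamma)$ for all $\gamma$, and $\inf\ell/\ell_M>0$.
\item[$(iii)$] $\ell$ gives the integrals of a speed function over the closed geodesics of $M$.
\end{enumerate}
\end{theo}

The restriction to finite $k$ is necessary.

\begin{theo}[Regularity and dimension]\label{thm:sharp}
Let $M$ be closed and $0<\alpha_0<1$. There is $c>0$ such that, for a Baire generic $\alpha_0$-H\"older speed function, any $C^k$ manifold realizing its periods as in Theorem \ref{thm:mls} has dimension at least $ck$. In particular, there is no $C^\infty$ realization.
\end{theo}

We do not treat manifolds with cusps, and we do not estimate $d$ or the pinching of $N$.

Our metrics have the form $e^{2u}g_X+|\nabla\zeta|^2$ on a vector bundle. As for the warped products of Bishop-O'Neill \cite{BO}, negative curvature comes from convexity of $u$. We lift each geodesic of $M$ to a curve in the bundle. Requiring these curves to be geodesics with the right lengths prescribes the $1$-jet of $u$ along them. An almost convex $u$ with these jets exists when each jet lies above the supporting functions of the others, and the main work is to find lifts for which this holds. They have three components, which handle pairs of geodesics separating after a short, a long and a very long time.

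Several ideas are borrowed. The third component is a dynamical version of Assouad's snowflake embedding \cite{As}. The interpolation follows the usual scheme for extending convex functions (see \cite{Gh}). The curvature of the bundle is absorbed as in Anderson's work \cite{An}, and the completion at infinity is of a standard type (see \cite{PV}).

The paper is organized as follows. Section \ref{sec:prel} gathers geometric preliminaries. Section \ref{sec:ineq} proves the key inequality in a Hilbert space, and Section \ref{sec:finite} makes the construction local. Theorem \ref{thm:main} is proved in Section \ref{sec:metric}, and the three other theorems in Section \ref{sec:cons}. Section \ref{sec:appl} gives examples.

\section{Preliminaries}\label{sec:prel}

\subsection{Bounded geometry}

Write $M=\Gamma\backslash X$. After rescaling $M$ and $N$, we may assume that the curvature of $X$ lies in $[-b^2,-1]$ and that $1\le f\le f_0$. We may also assume $k\ge3$. Let $\alpha_0\le1$ be a H\"older exponent of $f$. All objects below are $\Gamma$-equivariant and all estimates are uniform over $X$. In particular, smooth objects have each derivative bounded. The letters $C$ and $c$ stand for large and small positive constants.

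Fix $r_0\le1/10$, smaller than a tenth of the injectivity radius. Choose a $\Gamma$-invariant set $I\subset X$ with a bounded number of points in each unit ball, and smooth functions $\psi_y\ge0$, $y\in I$, supported in $B(y,r_0)$, with $\sum_y\psi_y^2=1$. The function
\[ d_y(x)=\sum_{y'}\psi_{y'}(x)^2\,d(y',y) \]
is within $r_0$ of $d(x,y)$, and its derivatives are bounded uniformly in $y$.

Colour $\Gamma\backslash I$ with $m_0$ colours so that distinct points at distance at most $5r_0$ have different colours. Then $\bb=\sum_y\psi_y\,\mathbf e_{\mathrm{colour}(y)}$ is a smooth map from $M$ to the unit sphere of $\R^{m_0}$, and
\begin{equation}\label{eq:b}
|\bb(x)-\bb(x')|=\sqrt2\quad\text{if } x,x'\in X,\ d(x,x')=3r_0 .
\end{equation}

We fix two smooth even functions on $\R$. The first one, $\theta$, has values in $[0,1]$, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. The second one, $\vartheta\ge0$, is supported in $[-1,1]$, has integral $1$, and $\vartheta(0)>0$.

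\subsection{The reparametrized flow}

Let $(\ph^s)$ be the time change of $(g^t)$ with $ds=f\,dt$. A prime denotes the derivative along $(\ph^s)$. The average $J^{-1}\int\vartheta(t/J)\,f\circ g^t\,dt$ differs from $f$ by the derivative along $(g^t)$ of a bounded, odd, uniformly continuous function. Sliding $h$ along the orbits, we see that it suffices to prove Theorem \ref{thm:main} for this average. So we assume that $f$ is smooth along the orbits with $\alpha_0$-H\"older derivatives, and that
\[ |f'|,\ |f''|\le\eps_0 , \]
where $\eps_0$ is a small number depending only on $X$ and $f_0$.

For $v\in T^1X$, let $x_v(s)$ be the base point of $\ph^sv$, let $x_v=x_v(0)$, and let $L_v$ be the geodesic line of $v$. For $x\in X$, let $s_v(x)$ be the time $s$ at which $x_v(s)$ is the projection of $x$ on $L_v$. The \emph{separation time} of $v$ and $w$ is
\[ T(v,w)=\sup\{T\ge0 \mid d(x_v(s),L_w)\le1\text{ for }|s|\le T\}, \]
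with $\sup\emptyset=0$. It is infinite exactly when $L_v=L_w$.

\begin{lemm}\label{lem:sep}
There are $\alpha\in(0,1]$ and $C_0$ such that the following holds, with $T=T(v,w)$.
\begin{enumerate}
\item[$(i)$] If $T<\infty$, then for one of the two signs, $d(x_v(\pm s),L_w)\ge\max(1,(s-T)/f_0)$ for all $s\ge T$.
\item[$(ii)$] If $T\ge C_0$, let $\bar w$ be the unit vector tangent to $L_w$ at the projection of $x_v$, oriented like $v$. Then
\begin{equation}\label{eq:close}
d(\ph^sv,\ph^s\bar w)^{\alpha_0}\le C_0e^{-\alpha(T-|s|)}\quad\text{for }|s|\le T .
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
The distance $D$ from $L_v$ to $L_w$, as a function of arclength on $L_v$, satisfies $(\sinh D)''\ge\sinh D$. At one of the times $s=\pm T$, it is at least $1$ and nondecreasing outwards. This gives $(i)$.

Let $[-t_-,t_+]$ be the interval of arclength corresponding to $|s|\le T$. By comparison, $d(g^tv,g^t\bar w)\le C(e^{t-t_+}+e^{-t-t_-})\le Ce^{-(T-|s|)/f_0}$ on this interval. Integrating the H\"older bound for $f$, we see that the times $s$ along the two orbits differ by at most $Ce^{-\alpha_0(T-|s|)/f_0}$. So $(ii)$ holds with $\alpha=\alpha_0^2/f_0$.
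\end{proof}

A pair of vectors satisfying \eqref{eq:close} for some $T\ge0$ is called \emph{$T$-close}. For a map $a$ from $T^1X$ to a Hilbert space, put
\[ \|a\|_\beta=\sup_v|a_v|+\sup\{e^{\beta T}|a_v-a_w| \mid (v,w)\text{ is }T\text{-close}\}. \]
We call $a$ \emph{$\beta$-regular} if it is smooth along the orbits and $\|a^{(j)}\|_\beta<\infty$ for all $j\ge0$. For instance, $f$ is $\alpha$-regular. A map with values in $\ell^2(I)$ has \emph{finite range} if the support of $a_v$ stays at bounded distance from $x_v$.

\subsection{Twisted metrics on vector bundles}

Let $E\to X$ be a Euclidean bundle with a metric connection $\nabla$ of curvature $\Omega$. We write its points as $(x,\zeta)$, and split tangent vectors into horizontal and vertical parts, as $V=(\xi,\hat\xi)$ or $W=(\eta,\hat\eta)$. The gradient of a function $u$ splits as $(u_x,u_\zeta)$. We denote by $u''(V)$ the second derivative of $u$ along the curve obtained by parallel transport of $\zeta+t\hat\xi$ to $\exp_x(t\xi)$. Consider the metric
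\[ g_u=Hg_X+|\nabla\zeta|^2,\qquad H=e^{2u}. \]
Its fibres are flat and totally geodesic. Let $(x,\zeta)$ be a unit speed curve such that $\Omega\zeta=0$, $\dot x\neq0$, and $x$ is a reparametrized geodesic. By the Euler-Lagrange equations, it is a geodesic of $g_u$ provided that
\begin{equation}\label{eq:geod}
u_x\in\R\dot x\quad\text{and}\quad \nabla^2\zeta=(1-|\nabla\zeta|^2)\,u_\zeta .
\end{equation}
Indeed, the only remaining equation is the one along $\dot x$, and it follows from the constancy of the speed.

\begin{lemm}\label{lem:curv}
Assume that at $(x,\zeta)$ we have $|\zeta|\le A$ and $|\Omega|,|\nabla\Omega|\le C_E$, and that $\Omega$ and $\nabla\Omega$ vanish on a subspace $E^0\subset E_x$. Denote by $\perp$ the component orthogonal to $E^0$. Let $\la\xi,\eta\ra=0$, and set $\Delta=|\xi||\hat\eta^\perp|+|\eta||\hat\xi^\perp|$, $\ p_1=|\eta||\la u_\zeta,\hat\xi\ra|$, $\ p_2=|\xi||\la u_\zeta,\hat\eta\ra|$. Then
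\begin{align*}
\Rm(V,W,W,V)\le{}&-H\Big[(1+H|u_\zeta|^2)|\xi|^2|\eta|^2+|\eta|^2u''(V)+|\xi|^2u''(W)+p_1^2+p_2^2\Big]\\
&+C\Delta\Big[(1+H^{-1})\Delta+(1+|u_x|)|\xi||\eta|+p_1+p_2\Big],
\end{align*}
where $C$ depends only on $A$ and $C_E$.
\end{lemm}

\begin{proof}
Use normal coordinates $\mathbf x$ at $x$ and the radial gauge. The connection form is then $\frac12\Omega(\mathbf x,\cdot)+\frac13(\nabla_{\mathbf x}\Omega)(\mathbf x,\cdot)+O(|\mathbf x|^3)$. Regard $V$ and $W$ as constant vector fields, and let $D$ be the Levi-Civita connection of $g_u$. We have
\[ \Rm(V,W,W,V)=VW\la V,W\ra-\tfrac12W^2|V|^2-\tfrac12V^2|W|^2+|D_VW|^2-\la D_VV,D_WW\ra . \]
With $\Omega$ and its derivatives evaluated on $(\xi,\eta)$, the first three terms add up to
\begin{align*}
&H\Rm_X(\xi,\eta,\eta,\xi)-H|\eta|^2\big(u''(V)+2du(V)^2\big)-H|\xi|^2\big(u''(W)+2du(W)^2\big)\\
&\qquad+3\la\hat\xi,\Omega\hat\eta\ra+\la\hat\xi,(\nabla_\eta\Omega)\zeta\ra-\la\hat\eta,(\nabla_\xi\Omega)\zeta\ra-\tfrac34|\Omega\zeta|^2 .
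\end{align*}
Define $J_{\hat\eta}$ by $\la J_{\hat\eta}\xi,\cdot\ra=\la\hat\eta,\Omega(\xi,\cdot)\zeta\ra$. For arbitrary $V$ and $W$, Koszul's formula gives
\[ D_VW=\Big(du(V)\eta+du(W)\xi-\la\xi,\eta\ra u_x+\tfrac1{2H}(J_{\hat\eta}\xi+J_{\hat\xi}\eta),\ -H\la\xi,\eta\ra u_\zeta\Big). \]
Bound $\Rm_X(\xi,\eta,\eta,\xi)$ by $-|\xi|^2|\eta|^2$. The terms without $\Omega$ then give the first line of the statement, plus
\[ H\big(|\eta|^2\la u_x,\xi\ra^2+|\xi|^2\la u_x,\eta\ra^2-|\xi|^2|\eta|^2|u_x|^2\big)\le0 . \]
We discard $-\frac34|\Omega\zeta|^2$. Since $|J_{\hat\eta}|\le C|\hat\eta^\perp|$, the other terms are bounded by the second line.
\end{proof}

\section{A convexity inequality for lifts of geodesics}\label{sec:ineq}

In this section we build an even map $Z=(z,a)$ from $T^1X$ to $\ell^2(I)\oplus\ell^2(I)$. Its acceleration $Z''$ will play the role of $u_\zeta$.

\subsection{Geodesics which separate quickly}

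\begin{lemm}\label{lem:z}
Given $K_0,r_1,T_0,\eps_1>0$, there is an even, $\alpha$-regular map $z:T^1X\to\ell^2(I)$ of finite range such that $|z'|,|z''|,|z'''|\le\eps_1$ and
\[ \la z''_v,z_w-z_v\ra\le\eps_1+\begin{cases}2K_0&\text{for all }v,w,\\ 0&\text{if }d(x_v,x_w)\le r_1,\\ -K_0&\text{if }d(x_v,x_w)\le r_1\text{ and }T(v,w)\le T_0.\end{cases} \]
\end{lemm}

\begin{proof}
Let $\Psi$ be smooth with values in $[0,1]$, equal to $1$ on $[0,r_1+3]$ and to $0$ beyond $r_1+4$. Put $T'=T_0+f_0(r_1+6)+1$. Let $\phi$ be the even compactly supported function with
\[ \phi''(s)=\vartheta(s-T')+\vartheta(s+T')-2\vartheta(s). \]
For large $J$, set $z=z^1+z^2$, where
\[ z^1_v(y)=J^{1/4}\,\Psi(d(y,L_v))\,\theta(s_v(y)/J),\qquad z^2_v(y)=K_0J^{-1/4}\int\phi(s)\,\psi_y(x_v(s))^2\,ds . \]
These maps are even, $\alpha$-regular and of finite range. Flowing $v$ for a time $t$ replaces $s_v$ by $s_v-t$ and $\phi$ by $\phi(\cdot-t)$. As $z^1_v$ has $O(J)$ nonzero coordinates, we get
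\[ |(z^1)^{(j)}|=O(J^{3/4-j}),\qquad |(z^2)^{(j)}|=O(J^{-1/4}). \]
So the derivatives of $z$ are small, and, uniformly in $v$ and $w$,
\[ \la z''_v,z_w\ra=K_0\int\phi''(s)\,\bar z_w(x_v(s))\,ds+O(J^{-1/2}), \]
where $\bar z_w=J^{-1/4}\sum_yz^1_w(y)\psi_y^2$ has values in $[0,1]$.

The integral is always at most $2$. It vanishes for $w=v$, because $\bar z_v(x_v(s))=1$ on the support of $\phi$. If $d(x_v,x_w)\le r_1$, then $\bar z_w(x_v(s))=1$ for $|s|\le1$, so the integral is at most $0$. If moreover $T(v,w)\le T_0$, Lemma \ref{lem:sep} $(i)$ shows that $\bar z_w(x_v(s))=0$ on $[T'-1,T'+1]$ or on the opposite interval. The integral is then at most $-1$.
\end{proof}

\subsection{Geodesics which separate slowly}

\begin{lemm}\label{lem:a}
There are $C,c_0>0$ such that, for every $\lambda\in(0,\alpha/4]$, there is an even, $\lambda$-regular map $a:T^1X\to\ell^2(I)$ with the following properties.
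\begin{enumerate}
\item[$(i)$] We have $|a'|\le\frac14$ and $|a''|,|a'''|\le C\sqrt\lambda$. For all $v,w$, we have $\la a''_v,a_w-a_v\ra\le1$.
\item[$(ii)$] For all $v,w$, we have $\lambda^2|a_v-a_w|^2\ge2c_0\,e^{-2\lambda T(v,w)}$.
\item[$(iii)$] If $(v,w)$ is $T$-close, then
\begin{gather*}
\la a''_v,a_w-a_v\ra\le-\tfrac{\lambda^2}2|a_w-a_v|^2+Ce^{-\alpha T},\qquad \big||a'_v|^2-|a'_w|^2\big|\le Ce^{-\alpha T},\\
|a'_v-a'_w|\le Ce^{-\lambda T},\qquad |a''_v-a''_w|\le C\sqrt\lambda\,e^{-\lambda T}.
\end{gather*}
\item[$(iv)$] The truncations $a^R_v(y)=\theta(d_y(x_v)/R)\,a_v(y)$ satisfy $\|(a^R-a)^{(j)}\|_{\lambda/2}\to0$ as $R\to\infty$, for each $j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\la s\ra$ be a smooth even function equal to $|s|$ for $|s|\ge1$, and let $\chi(s)=e^{-\lambda\la s\ra}$. For a small constant $\eta_0$, set
\[ a_v(y)=\Big(\frac{\eta_0}\lambda\int\chi(s)^2\,\psi_y(x_v(s))^2\,ds\Big)^{1/2}. \]
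Then $|a_v|^2=\eta_0\lambda^{-1}\int\chi^2\le C\eta_0\lambda^{-2}$ does not depend on $v$. Hence
\begin{equation}\label{eq:sphere}
\la a_v,a_w-a_v\ra=-\tfrac12|a_w-a_v|^2 .
\end{equation}

Flowing $v$ translates $\chi$, and $|\chi^{(j)}|\le C_j\lambda\chi$ for $j\ge1$. Therefore
\[ a^{(j)}_v(y)=\sqrt{\eta_0/\lambda}\;N_j\big(\chi\cdot\psi_y\circ x_v\big), \]
where $N_j$ is a positively homogeneous function on $L^2(\R)$. It is $1$-Lipschitz for $j=0$ and $C_j\lambda$-Lipschitz for $j\ge1$. This gives $|a^{(j)}|\le C_j\sqrt{\eta_0}$ for $j\ge1$. For a $T$-close pair,
\[ \sum_y\big\|\chi\cdot(\psi_y\circ x_v-\psi_y\circ x_w)\big\|_{L^2}^2\le C\int\chi^2\min\big(1,e^{-2\alpha(T-|s|)}\big)\,ds\le\frac C\lambda e^{-2\lambda T}. \]
So $|a_v-a_w|\le C\lambda^{-1}e^{-\lambda T}$, and $|a^{(j)}_v-a^{(j)}_w|\le C_je^{-\lambda T}$ for $j\ge1$.

If $d(y,x_v)\ge3$, the support of $\psi_y\circ x_v$ lies in $[2,\infty)$ or in $(-\infty,-2]$. Then $a_v^{(j)}(y)=(\pm\lambda)^ja_v(y)$, with a sign independent of $j$. Thus $a''-\lambda^2a$, $\ a'''-\lambda^2a'$ and $|a'|^2-\lambda^2|a|^2$ only involve the boundedly many coordinates $y$ near $x_v$.

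Every coordinate satisfies $a(y)=O(\sqrt{\eta_0/\lambda})$, and $a^{(j)}(y)=O(\sqrt{\eta_0\lambda})$ for $j\ge1$. The coordinates near $x_v$ depend on a bounded range of $s$. Between $T$-close vectors, they vary by at most $Ce^{-\alpha T}$ times these bounds. Together with \eqref{eq:sphere}, this proves $(i)$ and $(iii)$, once $\eta_0$ is fixed small enough.

By Lemma \ref{lem:sep} $(i)$, for one of the signs and all $s\ge T(v,w)+2f_0$, we have $a_w(y)=0$ whenever $\psi_y(x_v(\pm s))\ne0$. Hence $|a_v-a_w|^2\ge\eta_0\lambda^{-1}\int_{T(v,w)+2f_0}^\infty\chi^2$, which gives $(ii)$.

Finally, $(a^R-a)^{(j)}$ tends to $0$ uniformly and stays bounded for $\|\cdot\|_\lambda$. This implies $(iv)$.
\end{proof}

\subsection{The inequality}

Let $\rho(r)=(\sqrt{1+r^2}-1)/(16(1+b))$. The Hessian of $\rho(d(x_0,\cdot))$ is at most $\frac1{16}g_X$. For $\xi\in T_{x_0}X$, let
\[ m_\xi(x)=\theta(d(x_0,x))\,\la\xi,\exp_{x_0}^{-1}x\ra . \]
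This function has gradient $\xi$ at $x_0$, and $C^2$ norm at most $C|\xi|$.

Let $Z=(z,a)$, with $\eps_1\le\frac14$, so that $|Z'|^2\le\frac12$. Define
\[ u=\log f+\tfrac12\log(1-|Z'|^2),\qquad q=\frac{Z''}{1-|Z'|^2},\qquad \xi_v=f(v)\big(u'(v)-\la q_v,Z'_v\ra\big)\,v . \]
In view of \eqref{eq:geod}, these are the value and the gradient for which $s\mapsto(x_v(s),Z_{\ph^sv})$ is a unit speed geodesic. We compare the value at $w$ with a supporting function at $v$, by setting
\[ \cB(v,w)=u(v)+m_{\xi_v}(x_w)+\la q_v,Z_w-Z_v\ra-\rho(d(x_v,x_w))-u(w). \]

\begin{prop}\label{prop:macro}
The parameters can be chosen so that $m_{\xi_v}$ has $C^2$ norm at most $\frac1{32}$ and
\[ \cB(v,w)\le-c\,\Big(e^{-2\lambda T(v,w)}+\min\big(1,d(x_v,x_w)^2\big)\Big)\quad\text{for all }v,w . \]
\end{prop}

\begin{proof}
Take $K_0=\log f_0+10$, and $r_1$ with $\rho(r_1)=10K_0$. We shall choose $T_0\ge C_0$ large, then $\eps_1$ small, which fixes $z$, and finally $\lambda$ small. The constants $C$ below do not depend on $T_0$, $\eps_1$ or $\lambda$.

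The quantity $\eps_2=\sup(|u'|+|u''|+|\xi|+|q|)$ is as small as we wish in terms of $X$ and $f_0$, if $\eps_0$, $\eps_1$ and $\lambda$ are small. This gives the bound on $m_{\xi_v}$. Write $T=T(v,w)$ and $d=d(x_v,x_w)$.

We always have $u(v)-u(w)+m_{\xi_v}(x_w)\le\log f_0+2$. By Lemmas \ref{lem:z} and \ref{lem:a} $(i)$, if $d\ge r_1$, then
\[ \cB\le\log f_0+2+2(2K_0+2)-10K_0\le-1 . \]
If $d\le r_1$ and $T\le T_0$, then $\cB\le\log f_0+2-(K_0-2)\le-1$.

Assume now that $T>T_0$. As $\cB$ is even in $w$, we may write $w=\ph^\sigma\bar w$, with $\bar w$ given by Lemma \ref{lem:sep}. For $\lambda$ small in terms of $z$, we have $\min(\eps_1,C_ze^{-\alpha T})\le2\eps_1e^{-2\lambda T}$ for all $T\ge0$, where $C_z$ is any given constant depending on $z$. Since $z$ is $\alpha$-regular, Lemma \ref{lem:z} yields
\[ \la z''_v,z_{\bar w}-z_v\ra,\quad |z'_v-z'_{\bar w}|,\quad |z''_v-z''_{\bar w}|\ \le\ 4\eps_1e^{-2\lambda T}. \]
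Put
\[ \phi(\sigma)=u(v)+m_{\xi_v}(x_{\bar w}(\sigma))+\la q_v,Z_{\ph^\sigma\bar w}-Z_v\ra-u(\ph^\sigma\bar w), \]
so that $\cB=\phi(\sigma)-\rho(d)$. Lemma \ref{lem:a} $(ii)$ and $(iii)$ give
\[ \phi(0)\le-(c_0-C\eps_1)\,e^{-2\lambda T}+Ce^{-\alpha T}. \]
The definition of $\xi_v$ ensures that $\phi'(0)=0$ when $\bar w=v$. Using $u'=f'/f-\la q,Z'\ra$ and Lemma \ref{lem:a}, we obtain in general
\[ |\phi'(0)|\le C(\eps_1+\sqrt\lambda)\,e^{-\lambda T}+Ce^{-\alpha T}. \]

Moreover $|\phi'|,|\phi''|\le C_1\eps_2$ everywhere. As $d\ge|\sigma|/f_0$, we also have $\rho(d)\ge c_1\min(\sigma^2,|\sigma|)$. Here $C_1$ and $c_1$ depend only on $X$ and $f_0$, so we can arrange that $C_1\eps_2\le c_1/4$. Treating separately $|\sigma|\le1$ and $|\sigma|\ge1$, we get
\[ \cB\le\phi(0)+\phi'(0)^2/c_1-\tfrac12\rho(d). \]
Recall that $2\lambda\le\alpha/2$. For $T_0$ large and $\eps_1$, $\lambda$ small, the right side is therefore at most $-\frac{c_0}2e^{-2\lambda T}-\frac12\rho(d)$.
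\end{proof}

\section{Reduction to finite range}\label{sec:finite}

The map $a$ does not have finite range, and truncating it spoils Proposition \ref{prop:macro} for large $T$. We repair this with a third component, which has finitely many degrees of freedom and remembers the geodesic for much longer. From now on $Z$ is fixed, and
\[ \beta=\lambda/2,\qquad \nu=\frac\beta{3(k+2)},\qquad \lambda_j=\nu\,(1+1/j). \]

\subsection{A coordinate with long memory}

Given $l\ge1$, let $\Lambda$ act on $\R^D=(\R^{m_0})^l$ by multiplying the $j$-th factor by $\lambda_j$. Let $\bb_v\in\R^D$ consist of $l$ copies of $\bb(x_v)$. For $\omega=(\omega_+,\omega_-)\in\R^{2D}$ and small $\eps>0$, put
\[ S(v,\omega)=\tfrac12\la\Lambda\omega_+,\omega_+\ra-\tfrac12\la\Lambda\omega_-,\omega_-\ra-\la\bb_v,\omega_+-\omega_-\ra,\qquad \mathcal J=\frac{1+\eps^2S'}{1-\eps^2|S_\omega|^2}. \]
For functions of $(v,\omega)$, the prime is taken at fixed $\omega$, and the index $\omega$ denotes the gradient in $\omega$. Reversal acts by $(v,\omega_+,\omega_-)\mapsto(-v,\omega_-,\omega_+)$. For this action, $S$ is odd and $\mathcal J$ is even.

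\begin{lemm}\label{lem:omega}
There are $l$, $T_*$ and $c$ such that the following holds for all small $\eps$. There is a $\Gamma$-invariant, uniformly continuous map $\omega:T^1X\to\R^{2D}$, bounded independently of $\eps$, which solves $d\omega/ds=\mathcal J S_\omega$ along the orbits and satisfies $\omega_\pm(-v)=\omega_\mp(v)$. Moreover,
\[ |\omega(v)-\omega(\bar w)|\ge c\,e^{-3\nu T}\quad\text{whenever }T=T(v,w)\ge T_* . \]
\end{lemm}

\begin{proof}
For $\eps=0$, the equation is linear and hyperbolic. Its bounded solution is given by
\[ \omega^0_\pm(v)=\int_0^\infty e^{-s\Lambda}\,\bb_{\ph^{\pm s}v}\,ds . \]
For small $\eps$, the contraction principle gives a unique solution $\omega$ with $\sup|\omega-\omega^0|\le1$, and $\omega-\omega^0=O(\eps^2)$. It is uniformly continuous, and symmetric by uniqueness.

By symmetry, we may assume that the sign in Lemma \ref{lem:sep} $(i)$ is $+$. Define
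\[ \phi(s)=\bb(x_v(T+s))-\bb(x_{\bar w}(T+s))\quad\text{for }s\ge-T_*, \]
and $\phi(s)=0$ for $s<-T_*$. By \eqref{eq:close}, $|\phi(s)|\le C\min(1,e^{\alpha s})$. The distance between $x_v(T+s)$ and $x_{\bar w}(T+s)$ is at least $1$ for $s=0$, and less than $3r_0$ for $s=-C_1$, where $C_1$ is a constant. Take $T_*\ge C_0+C_1$. Then $\phi$ is uniformly Lipschitz on $[-C_1,0]$, and by \eqref{eq:b} it has norm $\sqrt2$ at some point of this interval.

Let $\hat\phi(\mu)=\int e^{-\mu s}\phi(s)\,ds$. We claim that there are $l$ and $c_1>0$, independent of $v$, $w$ and $T_*$, such that $\max_{j\le l}|\hat\phi(\lambda_j)|\ge c_1$. Otherwise, a sequence of such functions would converge, weak-star in $L^\infty$ and uniformly on $[-C_1,0]$, to a nonzero $\phi$ with the same bound and with $\hat\phi(\lambda_j)=0$ for all $j$. But $\hat\phi$ is holomorphic in the strip $0<\operatorname{Re}\mu<\alpha$, and the $\lambda_j$ accumulate inside this strip. So $\hat\phi=0$ and $\phi=0$, a contradiction.

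Put $\delta(s)=\omega(\ph^sv)-\omega(\ph^s\bar w)$. For $\eps=0$, the $j$-th block of $\delta_+(T-T_*)$ is $e^{-\lambda_jT_*}\hat\phi(\lambda_j)$. Hence in general
\[ |\delta(T-T_*)|\ge c_1e^{-2\nu T_*}-C\eps^2 . \]
On the other hand, $|d\delta/ds|\le3\nu|\delta|+Ce^{-\alpha(T-s)}$ on $[0,T]$. Gronwall's lemma gives
\[ |\delta(T-T_*)|\le e^{3\nu T}|\delta(0)|+Ce^{-\alpha T_*}. \]
Since $2\nu<\alpha$, we conclude by taking $T_*$ large and then $\eps$ small.
\end{proof}

\subsection{The final lifts}

Let $n_v\in\ell^2(I)$ be the normalization of $y\mapsto\int\vartheta(s/J-2)\,\psi_y(x_v(s))^2\,ds$. This vector has norm comparable to $J^{1/2}$, and its derivative has norm $O(J^{-1/2})$. We fix $J$ so large that $|n'|\le\nu/2$ and that $n_v$, $n_{-v}$ are supported near disjoint, distant segments of $L_v$. The map $n$ is $\alpha$-regular and has finite range.

Given $\eps$, choose $R$ such that $\|(a^R-a)^{(j)}\|_\beta\le\eps^2$ for $j\le3$. For $\omega$ in a fixed ball containing a neighbourhood of the solutions of Lemma \ref{lem:omega}, set
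\[ \cZ(v,\omega)=\big(z_v,\ a^R_v,\ \eps\,(n_v\otimes\omega_++n_{-v}\otimes\omega_-)\big)\in\ell^2(I;\R^{D+2}). \]
Define $U(v,\omega)$ by
\begin{equation}\label{eq:U}
e^{2U}f^{-2}+|\cZ'|^2=\frac{(1+\eps^2S')^2}{1-\eps^2|S_\omega|^2}.
\end{equation}

Fix $v$, and consider these objects as functions of $(s,\omega)$ through $(\ph^sv,\omega)$. Since $\la n,n'\ra=0$, we have
\[ e^{2U}f^{-2}ds^2+|d\cZ|^2=\big(e^{2U}f^{-2}+|\cZ'|^2\big)\,ds^2+\eps^2|d\omega|^2 . \]
Equation \eqref{eq:U} says that the function $s+\eps^2S$ has a gradient of norm $1$ for this metric. This gradient is
\[ \cD=\mathcal J^{-1}\partial_s+S_\omega\cdot\partial_\omega . \]
Its integral curves are therefore unit speed geodesics, with arclength $s+\eps^2S$. They solve the equation of Lemma \ref{lem:omega}. Put
\[ \fq=\frac{\cD^2\cZ}{1-|\cD\cZ|^2},\qquad \Xi=f\,\big(U'-\la\fq,\cZ'\ra\big)\,v . \]
The Euler-Lagrange equation of these geodesics in the variable $\omega$ reads
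\begin{equation}\label{eq:EL}
\partial_\omega U=\la\fq,\partial_\omega\cZ\ra .
\end{equation}
The maps $\cZ$, $U$, $\fq$, $\Xi$ are even under reversal. They are smooth in $\omega$. The maps $\cZ$, $U$, $\fq$ and their derivatives in $\omega$ are $\beta$-regular in $v$.

We write $\cZ_v$, $U_v$, $\fq_v$, $\Xi_v$ for the values at $(v,\omega(v))$, and define
\[ \cB_\eps(v;w,\omega_1)=U_v+m_{\Xi_v}(x_w)+\la\fq_v,\cZ(w,\omega_1)-\cZ_v\ra-\rho(d(x_v,x_w))-U(w,\omega_1). \]

\begin{prop}\label{prop:micro}
For $\eps$ small enough, $m_{\Xi_v}$ has $C^2$ norm at most $\frac1{16}$, and there is $c>0$ such that the following holds for all $v,w$.
\begin{enumerate}
\item[$(i)$] $\cB_\eps(v;w,\omega(w))\le-c\,\big(\min(1,d(x_v,x_w)^2)+|\cZ_v-\cZ_w|^2\big)$.
\item[$(ii)$] $\cB_\eps(v;\ph^\sigma v,\omega_1)\le-c\,\big(\sigma^2+|\omega_1-\omega(v)|^2\big)$ for $|\sigma|\le1$.
\item[$(iii)$] $d(x_v,x_w)+|\cZ_v-\cZ_w|\ge c\,e^{-3\nu T(v,w)}$.
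\end{enumerate}
\end{prop}

\begin{proof}
In this proof, $C$, $c_1$ and $c_2$ do not depend on $\eps$ or $R$. The differences $U-u$ and $\Xi-\xi$ are $O(\eps^2)$. So are the first two components of $\cZ-Z$ and of $\fq-q$, while the third components of $\cZ$ and $\fq$ are $O(\eps)$. The estimates on $U-u$ and $\cZ-Z$ hold for $\|\cdot\|_\beta$, with two derivatives in $(s,\omega)$.

Let $\mathcal E(w,\omega_1)=\cB_\eps(v;w,\omega_1)-\cB(v,w)$. It follows that $|\mathcal E|\le C\eps^2$. Moreover, if $(v,\bar w)$ is $T$-close and $|\sigma|\le1$, then
\begin{equation}\label{eq:E1}
|\mathcal E(\ph^\sigma\bar w,\omega_1)-\mathcal E(\ph^\sigma v,\omega_1)|\le C\eps^2e^{-\beta T}.
\end{equation}

By \eqref{eq:EL} and the definitions of $\Xi$ and $\xi$, the function $(\sigma,\omega_1)\mapsto\mathcal E(\ph^\sigma v,\omega_1)$ vanishes at $(0,\omega(v))$ together with its gradient. Its second derivatives are $O(\eps^2)$. As $\cZ$ is affine in $\omega$, its Hessian in $\omega_1$ is $-\partial^2_\omega U$.

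Let $Z^R=(z,a^R)$. Expanding \eqref{eq:U}, we find that $U$ is the sum of a function of $v$ and of
\[ \frac{\eps^2}{2(1-|(Z^R)'|^2)}\Big(2S'+|S_\omega|^2-|n'_v|^2|\omega_+|^2-|n'_{-v}|^2|\omega_-|^2\Big)+O(\eps^4). \]
Here $S'$ is linear in $\omega$, $\Lambda\ge\nu$ and $|n'|\le\nu/2$. Hence $\partial_\omega^2U\ge\eps^2\nu^2/2$ for small $\eps$. Taylor's formula gives
\begin{equation}\label{eq:E2}
\mathcal E(\ph^\sigma v,\omega_1)\le C\eps^2\sigma^2-\tfrac18\eps^2\nu^2|\omega_1-\omega(v)|^2 .
\end{equation}
Together with Proposition \ref{prop:macro}, this proves $(ii)$.

Let $T=T(v,w)\ge T_*$, and write $\pm w=\ph^\sigma\bar w$. We may assume that the sign is $+$. Suppose that $|\sigma|\le1$. By Lemma \ref{lem:omega},
\[ |\omega(w)-\omega(v)|\ge c_1e^{-3\nu T}-C|\sigma| . \]
Combining this with Proposition \ref{prop:macro}, \eqref{eq:E1} and \eqref{eq:E2}, we get for small $\eps$
\[ \cB_\eps(v;w,\omega(w))\le-c_2\big(\sigma^2+\eps^2|\omega(w)-\omega(v)|^2+\eps^2e^{-6\nu T}\big)+C\eps^2e^{-\beta T}. \]
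Since $6\nu<\beta$, the last term is absorbed for $T\ge T_1$, where $T_1$ does not depend on $\eps$. This gives $(i)$ in this range, because
\[ d(x_v,x_w)+|\cZ_v-\cZ_w|\le C\big(|\sigma|+|\omega(w)-\omega(v)|+e^{-\beta T}\big). \]
The third component of $\cZ$ shows that $|\cZ_v-\cZ_w|\ge\eps\,(c_1e^{-3\nu T}-C|\sigma|-Ce^{-\beta T})$. As $|\sigma|\le f_0\,d(x_v,x_w)$, this gives $(iii)$ in the same range, after increasing $T_1$.

In the remaining cases, $T\le T_1$ or $d(x_v,x_w)\ge1/f_0$. Then $\cB$ is bounded above by a negative constant independent of $\eps$. Since $|\mathcal E|\le C\eps^2$ and $\cZ$ is bounded, $(i)$ holds for small $\eps$. Assertion $(iii)$ is clear if $d(x_v,x_w)\ge1/f_0$, and follows from Lemma \ref{lem:a} $(ii)$ if $T\le T_1$.
\end{proof}

We fix $\eps$ and $R$ from now on. There is $R_1$ such that $\cZ(v,\omega)$ and all its derivatives are supported in $B(x_v,R_1)$.

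\section{Construction of the metric}\label{sec:metric}

\subsection{A bundle which is flat on nearby coordinates}

\begin{lemm}\label{lem:bundle}
There is $C_E$ such that, for every $r$, some trivial Euclidean bundle over $M$ has a smooth metric connection with $|\Omega|,|\nabla\Omega|\le C_E$ and with the following property. Its lift to $X$ has an equivariant family of parallel sections $e_y$, $y\in I$, defined over $\{d_y<r\}$ and orthonormal where defined.
\end{lemm}

\begin{proof}
Consider the pairs $(y',y)\in I^2$ with $d(y',y)\le r+3$. Two distinct pairs conflict if their first points are at distance at most $2r_0$. Each pair has boundedly many conflicts, and none with its own $\Gamma$-translates. So we can label the pairs $\Gamma$-invariantly by finitely many orthonormal vectors $\mathbf e_{(y',y)}$, in such a way that conflicting pairs have different labels. Over $\{d_y<r+2\}$, put
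\[ e_y=\sum_{y'}\psi_{y'}\,\mathbf e_{(y',y)} . \]
Near any point, these unit vectors involve disjoint sets of labels, and $\la e_y,de_y\ra=0$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[ \nabla\zeta=d\zeta+\sum_y\chi(d_y-r)\,\big(\la de_y,\zeta\ra e_y-\la e_y,\zeta\ra\,de_y\big). \]
Then $\nabla e_y=0$ where $d_y<r$. The summands act locally on mutually orthogonal subspaces. So the operator norms of the connection form and of its derivatives are bounded independently of $r$.
\end{proof}

Let $E\to X$ be the tensor product of this bundle with $\R^{D+2}$. Through the sections $e_y$, a vector of $\ell^2(I;\R^{D+2})$ supported in $B(x,R_1)$ becomes a parallel section of $E$ over $B(x,r-R_1-1)$. This identification preserves scalar products. We put
\[ p(v)=(x_v,\cZ_v)\in E,\qquad \cK=p(T^1X). \]
The set $\cK$ is closed. By Proposition \ref{prop:micro} $(iii)$, the point $p(v)$ determines $\pm v$.

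\subsection{Almost convex interpolation}

For $\kappa>0$, consider the supporting functions
\[ \cG_v(x,\zeta)=U_v+m_{\Xi_v}(x)+\la\fq_v,\zeta-\cZ_v\ra+\kappa|\zeta-\cZ_v|^2-\rho(d(x_v,x)). \]
They satisfy $\cG_v''(V)\ge-\frac18|\xi|^2+2\kappa|\hat\xi|^2$. We now fix three constants, which do not depend on $r$.

First, $\kappa$ is so small that Proposition \ref{prop:micro} $(i)$ and $(ii)$ still hold when $\kappa|\cZ(w,\omega_1)-\cZ_v|^2$ is added to $\cB_\eps$. Next, $A\ge2+\sup|\cZ|$ is so large that $\la\partial_\zeta\cG_v,\zeta\ra\ge2$ for $|\zeta|\ge A-1$. Finally, $r_2$ is so large that
\[ \cG_v(x,\zeta)\le\cG_w(x,\zeta)-3\quad\text{if }|\zeta|\le A,\ \ x_w=x,\ \ d(x_v,x)\ge r_2-1 . \]
We assume $r\ge r_2+R_1+4$, and only use $\cG_v$ over $B(x_v,r_2+1)$. Let $E_A=\{|\zeta|\le A\}$.

\begin{prop}\label{prop:interp}
There is a $\Gamma$-invariant function $u_0$ on $E_A$, with bounded derivatives up to order $k+1$, such that
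\begin{enumerate}
\item[$(i)$] at $p(v)$, it has value $U_v$ and gradient $(\Xi_v,\fq_v)$;
\item[$(ii)$] $u_0''(V)\ge-\frac15|\xi|^2+\frac32\kappa|\hat\xi|^2$;
\item[$(iii)$] $|u_0|$ and $|du_0|$ are bounded independently of $r$, and $\la\partial_\zeta u_0,\zeta\ra\ge1$ for $|\zeta|\ge A-1$.
\end{enumerate}
There is also an invariant field $\Theta$ of linear maps $\Theta_{(x,\zeta)}:T_xX\to E_x$, with the same regularity and vanishing for $|\zeta|\ge A-1$, such that $\nabla\zeta-\Theta\,dx$ vanishes along the curves $s\mapsto p(\ph^sv)$.
\end{prop}

\begin{proof}
\emph{Step 1: local models.} For a line $L=L_v$, let $\Sigma_L\subset E$ be the submanifold parametrized by $(s,\omega)\mapsto(x_v(s),\cZ(\ph^sv,\omega))$. For $(x,\zeta)$ near $\Sigma_L$, let $s=s_v(x)$, and let $\omega$ minimize $|\zeta-\cZ(\ph^sv,\omega)|$. Evaluating $U$, $\fq$ and $\cZ$ at $(\ph^sv,\omega)$, set
\[ u_L(x,\zeta)=U+\la\fq,\zeta-\cZ\ra+C_1\big(|\zeta-\cZ|^2+d(x,L)^2\big). \]
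This function depends only on $L$. By \eqref{eq:EL}, it has value $U$ and gradient $(\Xi,\fq)$ along $\Sigma_L$. So $u_L-\cG_v$ vanishes at $p(v)$ together with its gradient.

Its Hessian at this point is uniformly positive on the tangent space of $\Sigma_L$, by Proposition \ref{prop:micro} $(ii)$. The term in parentheses has a nonnegative Hessian, which is uniformly positive transversally to $\Sigma_L$. For $C_1$ large, the Hessian of $u_L-\cG_v$ at $p(v)$ is thus uniformly positive definite.

\emph{Step 2: Whitney extension.} Suppose that $p(v)$ and $p(w)$ are at a small distance $\delta$, and let $T=T(v,w)$. Proposition \ref{prop:micro} $(iii)$ gives $e^{-3\nu T}\le C\delta$. The local models are obtained by smooth operations from $\beta$-regular data. Hence, on a ball of fixed radius around $p(v)$,
\[ \|u_{L_v}-u_{L_w}\|_{C^{k+2}}\le Ce^{-\beta T}\le C\delta^{k+2}. \]

Assign to $p(v)$ the Taylor polynomial of order $k+1$ of $u_{L_v}$. By this estimate, the derivatives of order $j$ of the polynomials at $p(v)$ and $p(w)$ differ at $p(w)$ by $O(\delta^{k+2-j})$. This is the hypothesis of Whitney's extension theorem \cite[Chapter VI, Theorem 4]{St}, which provides a $C^{k+1,1}$ function with these jets and with controlled norm. We apply it in charts of $\Gamma\backslash E$ and use a partition of unity. We obtain an invariant function $\tilde u$ near $\cK$, uniformly $C^{k+1,1}$, with the same $(k+1)$-jet as $u_{L_v}$ at each $p(v)$.

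The same argument applies to the local models $ds_v\otimes\mathcal J\cD\cZ$. After a cutoff, it gives $\Theta$.

\emph{Step 3: supporting functions.} Let $\cN$ be a small uniform neighbourhood of $\cK$. For $p\in\cN$, define $\cG_p$ over the ball of radius $r_2$ by the same formula as $\cG_v$, using the value and the gradient of $\tilde u$ at $p$, and radial parallel transport. As $\cN$ shrinks, each $\cG_p$ becomes uniformly $C^2$ close to some $\cG_v$. So the $\cG_p$ satisfy $(ii)$ and $(iii)$ with room to spare. By Step 1, the same is true for $\tilde u$ on $\cN$.

We claim that $\cG_p\le\tilde u$ on $\cN$ for all $p\in\cN$, if $\cN$ is small. By Step 1 and uniform continuity of the Hessians, this holds within a distance $\delta_0$ of $p$, where $\delta_0$ does not depend on $\cN$. At larger distances, it follows from the strict inequality of Proposition \ref{prop:micro} $(i)$, by shrinking $\cN$. Thus $\tilde u=\sup_p\cG_p$ on $\cN$.

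\emph{Step 4: gluing.} Let $\chi$ be a smooth invariant function with values in $[0,1]$, equal to $0$ near $\cK$ and to $1$ near $\partial\cN$. Choose $\delta>0$ so small that $\tilde u-4\delta\chi$ still satisfies $(ii)$ and $(iii)$. Choose an invariant, uniformly locally finite set $\mathcal P\subset\cN$, so dense that $\max_{p\in\mathcal P}\cG_p\ge\tilde u-\delta$ on $\cN$.

Let $u_0$ be the regularized maximum \cite[Lemma I.5.18]{De}, with parameter $\delta/10$, of the functions
\[ \tilde u-4\delta\chi\qquad\text{and}\qquad \cG_p-2\delta,\quad p\in\mathcal P . \]
Recall that the regularized maximum is smooth, convex and nondecreasing, commutes with the addition of constants, and ignores any entry lying at least $\delta/5$ below the maximum. Each of our functions is ignored near the boundary of its domain. For the first one, this is because $\chi=1$ there, and for the others it follows from the choice of $r_2$. So $u_0$ is well defined and has the required regularity.

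Near $\cK$ we have $u_0=\tilde u$, which gives $(i)$. At each point, $du_0$ is a convex combination of the differentials of the functions involved, and $u_0''$ is at least the same combination of their second derivatives. This gives $(ii)$ and $(iii)$.
\end{proof}

\subsection{Negative curvature}

We now add a term which is very convex in the directions where $E$ is not flat. Given $Q_\infty$ large and $\eps_3$ small, we can take $r$ so large that there is a smooth function $Q:\R_+\to[0,Q_\infty]$ with
\[ Q=0\text{ on }[0,R_1+2],\qquad Q=Q_\infty\text{ on }[r-1,\infty),\qquad |Q'|,|Q''|\le\eps_3(Q+\kappa). \]
Let $\zeta_y\in\R^{D+2}$ be the component of $\zeta$ along $e_y$. Put
\[ \cQ(x,\zeta)=Q_\infty|\zeta|^2-\sum_y\big(Q_\infty-Q(d_y(x))\big)|\zeta_y|^2\ge0,\qquad \hat u=u_0+\cQ . \]
Since $\cQ$ and $d\cQ$ vanish on $\cK$, the function $\hat u$ still satisfies Proposition \ref{prop:interp} $(i)$.

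\begin{lemm}\label{lem:neg}
One can choose $\eps_3$ and $Q_\infty$ so that $g_{\hat u}$ has the following property on $E_A$. Every plane making an angle $\varsigma$ with the vertical has curvature at most $-c\varsigma^2$.
\end{lemm}

\begin{proof}
The constants $C$ below do not depend on $\eps_3$, $Q_\infty$ or $r$. Let $E^0\subset E_x$ be spanned by the directions $e_y$ with $d_y(x)<r-1$. The $e_y$ are parallel near $x$, so $\Omega$ and $\nabla\Omega$ vanish on $E^0$. For the same reason, writing $Q_y=Q\circ d_y$, we have
\[ \cQ''(V)=2\cQ(x,\hat\xi)+4\sum_ydQ_y(\xi)\la\zeta_y,\hat\xi_y\ra+\sum_y\operatorname{Hess}Q_y(\xi,\xi)|\zeta_y|^2 . \]
The Cauchy-Schwarz inequality and the bounds on $Q$ give
\[ \cQ''(V)\ge\cQ(x,\hat\xi)-\tfrac\kappa2|\hat\xi|^2-C\eps_3(1+\cQ)|\xi|^2 . \]
As $\cQ(x,\hat\xi)\ge Q_\infty|\hat\xi^\perp|^2$, we obtain
\[ \hat u''(V)\ge-\big(\tfrac15+C\eps_3(1+\cQ)\big)|\xi|^2+\kappa|\hat\xi|^2+Q_\infty|\hat\xi^\perp|^2 . \]

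Next, $H=e^{2\hat u}\ge e^{2\cQ}/C$ and $|\hat u_x|\le C(1+\cQ)\le CH$. Also $\la\hat u_\zeta,\zeta\ra\ge2\cQ-C$, so that $1+\cQ\le C(1+H|\hat u_\zeta|^2)$. We fix $\eps_3$ small accordingly. Lemma \ref{lem:curv} then yields, when $\la\xi,\eta\ra=0$,
\begin{align*}
H^{-1}\Rm(V,W,W,V)\le{}&-\tfrac12|\xi|^2|\eta|^2-\kappa\big(|\eta|^2|\hat\xi|^2+|\xi|^2|\hat\eta|^2\big)-\tfrac12Q_\infty\Delta^2-p_1^2-p_2^2\\
&+C\Delta\big(\Delta+|\xi||\eta|+p_1+p_2\big).
\end{align*}
For $Q_\infty$ large, the second line is absorbed by the first. We now fix $Q_\infty$ and $r$, so that $H$ is bounded.

Every plane has an orthonormal basis $V,W$ with $\la\xi,\eta\ra=0$. For such a basis, the estimate gives $\Rm(V,W,W,V)\le-c(|\xi|^2+|\eta|^2)$, which proves the lemma.
\end{proof}

To make the vertical planes negatively curved as well, we set, for small $\tau>0$,
\[ g=g_{\hat u}+\tau\,|\zeta|^2\,|\nabla\zeta-\Theta\,dx|^2 . \]
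The metric induced on the fibres is $(1+\tau|\zeta|^2)|d\zeta|^2$, whose curvature is $-2\tau+O(\tau^2)$. Their second fundamental form is $O(\tau)$. By the Gauss equation, vertical planes have curvature $-2\tau+O(\tau^2)$ in $g$.

At each point, the change in sectional curvature is an $O(\tau)$-Lipschitz function of the plane. So a plane at an angle $\varsigma$ from the vertical has curvature at most
\[ -c\varsigma^2-2\tau+C\tau\varsigma+C\tau^2\le-\tau , \]
if $\tau$ is small enough. Thus $g$ has pinched negative curvature on $E_A$.

\subsection{Completion at infinity}

For $A-1\le|\zeta|\le A$, we have $g=Hg_X+(1+\tau|\zeta|^2)|\nabla\zeta|^2$, and $H$ increases radially. In terms of radial arclength, $g=dt^2+g_t$ for $0\le t\le t_0$, where $g_t$ is a metric on the unit sphere bundle. The shape operator $\mathcal S$ of the level sets is positive.

We replace this collar by $dt^2+e^{2\phi(t)}g_{\varrho(t)}$, $t\ge0$. Here $\varrho(t)=t$ for $t\le t_0/2$, $\varrho$ is constant for $t\ge t_0$, and $\phi$ is convex and vanishes near $0$. Let $e_1,e_2$ be orthonormal and tangent to a level set. For $t\le t_0/2$, the plane spanned by $\cos\varsigma\,e_1+\sin\varsigma\,\partial_t$ and $e_2$ has curvature
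\begin{multline*}
\cos^2\varsigma\,\Big(e^{-2\phi}K_{g_t}(e_1,e_2)-\det(\mathcal S+\phi')|_{e_1,e_2}\Big)\\
-\sin^2\varsigma\,\big\la(\partial_t\mathcal S+\phi''+(\mathcal S+\phi')^2)e_2,e_2\big\ra+e^{-\phi}\mathcal C,
\end{multline*}
where the Codazzi term $\mathcal C$ is bounded and does not depend on $\phi$. Comparing with $\phi=0$, we see that this is at most $-\tau+C\min(\phi,1)-(\phi')^2$.

Let $\phi'$ increase from $0$ to a large constant $\mu$, so quickly that $t<t_0/2$ and $C\phi\le\tau/2$ in the meantime. Then keep $\phi'=\mu$. From that point on, the curvature is $-\mu^2+O(\mu)$, including where $\varrho(t)\ne t$.

We obtain a complete invariant $C^k$ metric with pinched negative curvature on a manifold $Y$ diffeomorphic to $E$. It coincides with $g$ near $\cK$. Its quotient is $N=M\times\R^d$.

\subsection{Proof of Theorem \ref{thm:main}}

The curves $s\mapsto p(\ph^sv)$ are integral curves of $\cD$. By Proposition \ref{prop:interp} $(i)$, they have arclength $s+\eps^2S$ for $g_{\hat u}$ and satisfy \eqref{eq:geod}. We also have $\Omega\zeta=0$ along them. So they are geodesics of $g_{\hat u}$. The tensor $g-g_{\hat u}$ is the square of a form which vanishes on their velocity. Hence they are geodesics of $Y$, with the same arclength.

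Let $\hat p(v)$ be the unit tangent vector of this geodesic at $p(v)$, and set
\[ h(v)=g_N^{-\eps^2S(v,\omega(v))}\,\hat p(v). \]
Then $h(\ph^sv)=g_N^sh(v)$. Since $S$ is odd and $p$ is even, $h(-v)=-h(v)$. This proves $(i)$.

The map $h$ is equivariant and uniformly continuous. The base point of $h(v)$ is at bounded distance from $(x_v,0)$. This shows that $h$ is proper, and it proves $(iii)$.

In particular, the zero section is a quasi-isometric embedding of $X$ in $Y$. It extends to an embedding of $\partial_\infty X$ in $\partial_\infty Y$, whose image contains the limit set of $\Gamma$. The geodesic of $h(v)$ joins the images of the endpoints $v_\pm$ of $v$. So $h$ is injective, and its image consists of all the vectors with both endpoints in $\partial_\infty X$. Nonwandering vectors have both endpoints in the limit set, which proves $(ii)$. \qed

\section{Gibbs measures and length spectra}\label{sec:cons}

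\subsection{Proof of Theorem \ref{thm:gibbs}}

The pressure $P(F)$ is the critical exponent of $\sum_\gamma\exp\int_x^{\gamma x}(F-t)$, see \cite{PPS}. Since $\inf f>0$, the series $\sum_\gamma\exp(-s\int_x^{\gamma x}f)$ converges for $s>1$ and diverges for $s<1$. By Theorem \ref{thm:main} $(iii)$, $N$ has critical exponent $1$.

For $\xi\in\partial_\infty X$, let $C_\xi(x,y)=\lim_{z\to\xi}(\int_x^zf-\int_y^zf)$. The Patterson density $(\mu_x)$ of $F$ satisfies $d\mu_x=e^{-C_\xi(x,y)}d\mu_y$. As $F$ is reversible, we use the same density at both ends. In Hopf coordinates, the Gibbs measure is then $d\mu_{x_v}(v_-)\,d\mu_{x_v}(v_+)\,dt$.

Let $o(v)\in Y$ be the base point of $h(v)$, and let $B$ be the Busemann cocycle of $Y$. If $v_+=w_+=\xi$, the orbits of $v$ and $w$ are asymptotic. The uniform continuity of $h$ and Theorem \ref{thm:main} $(i)$ give
\[ B_\xi(o(v),o(w))=C_\xi(x_v,x_w). \]
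Let $v_{x,\xi}$ be the unit vector at $x$ pointing to $\xi$. It follows that
\[ d\nu_o(\xi)=e^{-B_\xi(o,\,o(v_{x,\xi}))}\,d\mu_x(\xi),\qquad o\in Y, \]
does not depend on $x$. This is an equivariant conformal density of dimension $1$, supported on the limit set.

Since $o(-v)=o(v)$, its Bowen-Margulis measure at $h(v)$ is
\[ d\nu_{o(v)}(v_-)\,d\nu_{o(v)}(v_+)\,ds=f(v)\,d\mu_{x_v}(v_-)\,d\mu_{x_v}(v_+)\,dt . \]
This is $h_*(f\,m_F)$. The last assertion follows, because $f$ is bounded above and below. \qed

\medskip
When $M$ is closed, the equilibrium state of $F$ is unique and has positive entropy. So $\int F\,d\mu<P(F)$ for every invariant probability measure $\mu$. A long symmetric average of $F$ along the flow is then smaller than $P(F)$ everywhere, as claimed in the introduction.

\subsection{Proof of Theorem \ref{thm:mls}}

Assume $(i)$. The orbit map is a quasi-isometry onto the convex hull of the limit set, so its boundary extension is H\"older. The Busemann cocycle of the realizing manifold is therefore a H\"older cocycle on $\partial_\infty X$, with periods $\ell$. This gives $(ii)$.

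Assume $(ii)$. By Ledrappier's correspondence \cite{Le}, the periods of a H\"older cocycle are the integrals of a H\"older function over the closed geodesics. Since $\ell(\gamma^{-1})=\ell(\gamma)$, we may replace this function by its even part. Periodic measures are dense among invariant probability measures, so its integral against each of these is at least $\inf\ell/\ell_M$. A long symmetric average along the flow is then positive. This gives $(iii)$.

Finally, $(iii)$ implies $(i)$ by Theorem \ref{thm:main}. Indeed, the nonwandering set of $N$ lies in the compact set $h(T^1M)$, so $N$ is convex cocompact. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

We use the distance $\sup|\ell-\ell'|/\ell_M$ between length spectra. Consider a $C^k$ realization of dimension $n$, and a compact connected smooth domain $N_0$ containing its closed geodesics. Then $\ell(\gamma)$ is the minimal length of a loop of $N_0$ mapped to the class of $\gamma$ by $\pi_1(N_0)\to\Gamma$. There are countably many possibilities for $N_0$ and for this homomorphism.

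Fix one of them, together with integer bounds for $\ell/\ell_M$ and for the $C^k$ norms of the metric and of its inverse. On the resulting set of metrics, $\ell$ is a Lipschitz function for the $C^0$ distance. A bounded subset of $C^k$ in dimension $n$ can be covered by $\exp(C\delta^{-n/k})$ balls of $C^0$ radius $\delta$, by \cite{KT}. So the spectra realized with given $n$ and $k$ form a countable union of sets $\mathcal S$ satisfying this covering bound.

On the other hand, for large $t$, the manifold $M$ has at least $e^{c_1t}$ primitive unoriented closed geodesics of length at most $t$. Their unit tangent bundles are at mutual distance at least $e^{-C_1t}$. Indeed, two closer ones would have lifts that stay very close over a length $4t$. The commutator of the corresponding isometries would then move a point by less than the injectivity radius, so the two lifts would coincide.

Around any subfamily of these geodesics, we can add to a given speed function reversible bumps of height $\delta=\delta_1e^{-\alpha_0C_1t}$ and width $\frac12e^{-C_1t}$. This changes the function by $O(\delta_1)$ in H\"older norm. Hence every open set of speed functions contains, for arbitrarily small $\delta$, at least $\exp(c\,\delta^{-c_2})$ functions with $\delta$-separated spectra, where $c_2=c_1/(\alpha_0C_1)$.

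If $n/k<c_2$, the speed functions with spectrum in a given $\mathcal S$ therefore form a nowhere dense set. Baire's theorem concludes the proof. \qed

\section{Applications}\label{sec:appl}

In the first two examples, $\Gamma$ is the fundamental group of a closed negatively curved manifold. In all of them, $k$ is an arbitrary finite integer.

\subsection{Random walks}

Let $\mu$ be a symmetric probability measure on $\Gamma$ with finite generating support. Its Green metric is hyperbolic and quasi-isometric to a word metric \cite{BHM}. Its stable lengths are the periods of the Martin cocycle, which is H\"older \cite{INO}. By Theorem \ref{thm:mls}, they form the marked length spectrum of a convex cocompact $C^k$ manifold $N$ with pinched negative curvature.

Two invariant hyperbolic metrics on $\Gamma$, quasi-isometric to a word metric and with the same stable lengths, are at bounded distance \cite{Fu}. By \cite[Theorem 1.5]{BHM}, the harmonic measure of $\mu$ is thus equivalent to the Patterson-Sullivan measure of $N$. So \emph{every} such harmonic measure is, up to equivalence, a Riemannian Patterson-Sullivan measure. In particular, the singularity conjecture of \cite{KL} has no analogue for convex cocompact manifolds of variable curvature, even for surface groups.

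\subsection{Anosov representations}

Let $\rho:\Gamma\to\mathrm{SL}(n,\R)$ be projective Anosov, for instance a Hitchin representation of a surface group. Let $\ell_\rho(\gamma)$ be the logarithm of the ratio between the largest and smallest moduli of the eigenvalues of $\rho(\gamma)$. This function is invariant under inversion and comparable to $\ell_M$. It gives the periods of a H\"older cocycle, namely the sum of the norm cocycles of $\rho$ and of its dual \cite{Sa}. Hence $\ell_\rho$ is the marked length spectrum of a convex cocompact $C^k$ manifold with pinched negative curvature.

\subsection{The mixing assumption}

Let $M$ be a hyperbolic pair of pants with three funnels. Cut it into a simply connected piece along two disjoint complete geodesics whose ends go out in the funnels. The geodesic of a nonwandering vector $v$ crosses them at times $t_i$. The crossings are uniformly transverse, and the gaps between them are bounded above and below.

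For large $J$, the function $J^{-1}\sum_i\vartheta(t_i/J)$ is positive, reversible and Lipschitz on the nonwandering set. It extends to a speed function, whose periods count the crossings. All closed geodesics of the resulting manifold $N$ have integer length, so its geodesic flow is not topologically mixing on the nonwandering set \cite{Da}. The mixing assumption in the third criterion of \cite{PS} is therefore not automatic for $C^k$ metrics.

\end{document}
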